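\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbf N}
\newcommand{\C}{\mathbf C}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[Natural correspondences in $p$-solvable groups]{Natural character correspondences in $p$-solvable groups for every prime $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
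Let $p$ be any prime and let $G$ be a finite $p$-solvable group. To each irreducible $\overline{\Q}_p$-valued character of $G$ we attach, without making choices, an irreducible character of the normalizer of a $p$-subgroup. This gives canonical bijections for the Alperin--McKay and Alperin weight conjectures, and the same method gives a canonical involution for Dade's conjecture. For odd $p$ our Alperin--McKay bijection commutes with irreducible induction. For $p=2$ all these correspondences preserve fields of values over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a $p$-block of a finite group $G$, with defect group $D$ and Brauer correspondent $b$ in $\N_G(D)$, and write $\Irr_0(B)$ for its set of irreducible characters of height zero. The \emph{Alperin--McKay conjecture} predicts that $|\Irr_0(B)|=|\Irr_0(b)|$. Okuyama and Wajima \cite{OW} proved this for $p$-solvable groups. One would like the equality to come from a bijection that involves no choices. For characters of $p'$-degree, Isaacs \cite{I73} found such a bijection when $|G|$ is odd, and when $G$ is solvable and $p=2$. Giannelli, Murray and Tent \cite{GMT} extended the second result to all $2$-blocks of solvable groups.

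For odd primes there is a well-known obstruction, recalled in \cite{GMT}. The group $\mathrm{GL}_2(3)$ has two characters of degree $2$ with field of values $\Q(\sqrt{-2})$, whereas its Sylow $3$-normalizer is a rational group. We show that for $p$-solvable groups the only obstruction lies in the coefficients. Once a prime above $p$ is fixed, as it must be in order to define Brauer characters, no further choice is needed.

Accordingly, all our characters take values in $\overline{\Q}_p$. We call a correspondence \emph{natural} if it is given by an explicit rule whose outcome depends on no choices, and if it commutes with group isomorphisms and with $\Gal(\overline{\Q}_p/\Q_p)$. For $\chi\in\Irr(G)$ and $\psi\in\Irr(H)$ we write $\chi\approx\psi$ if the ratio of $|G|/\chi(1)$ to $|H|/\psi(1)$ lies in $\pm1+p\mathbb Z_p$. This says that $\chi$ and $\psi$ have the same defect and satisfy the Isaacs--Navarro congruence.

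\begin{theorem}\label{AM}
Let $G$ be a finite $p$-solvable group, let $B$ be a $p$-block of $G$ with defect group $D$, and let $b$ be its Brauer correspondent. There is a natural bijection $\chi\mapsto\chi^*$ from $\Irr_0(B)$ onto $\Irr_0(b)$. We have $\chi\approx\chi^*$, and the two characters have the same field of values and the same Schur index over $\Q_p$. If $p$ is odd and $D\le H\le G$, then the following hold.
\begin{itemize}
\item[(i)] If $\chi=\eta^G$, where $\eta\in\Irr(H)$ lies in a block with defect group $D$, then $\chi^*=(\eta^*)^{\N_G(D)}$.
\item[(ii)] If $D\in\Syl_p(G)$ and $\chi_H$ is irreducible, then $(\chi_H)^*=(\chi^*)_{\N_H(D)}$.
\end{itemize}
\end{theorem}

This bijection is part of a correspondence defined on characters of all heights. Navarro \cite{N02} associated to each $\chi\in\Irr(G)$ a \emph{vertex} $(Q,\delta)$, unique up to conjugacy, where $Q$ is a $p$-subgroup and $\delta\in\Irr(Q)$. Let $\Irr(G\,|\,Q)$ be the set of characters having a vertex with first entry $Q$.

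\begin{theorem}\label{all}
Let $Q$ be a $p$-subgroup of a finite $p$-solvable group $G$. There is a natural injection
$$\Irr(G\,|\,Q)\longrightarrow\Irr(\N_G(Q)),\qquad\chi\longmapsto\chi^*.$$
The block of $\chi^*$ induces to that of $\chi$, we have $\chi\approx\chi^*$, and the two characters have the same field of values and the same Schur index over $\Q_p$. These maps induce a natural block-preserving bijection from $\IBr(G)$ onto the set of conjugacy classes of $p$-weights of $G$.
\end{theorem}

Next let $C$ be a chain $1=P_0<\dots<P_n$ of $p$-subgroups, with stabilizer $G_C$. Let $\mathcal C(B)$ be the set of $G$-classes of pairs $(C,\psi)$ such that $\psi\in\Irr(G_C)$ belongs to the central idempotent $\Br_{P_n}(e_B)$ of the modular group algebra of $G_C$ (see \cite{KR}). Dade's conjecture, proved for $p$-solvable groups by Robinson \cite{R}, compares the pairs with $n$ even to those with $n$ odd.

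\begin{theorem}\label{dade}
Let $B$ be a $p$-block of positive defect of a finite $p$-solvable group. There is a natural involution $(C,\psi)\mapsto(C',\psi')$ of $\mathcal C(B)$ such that the lengths of $C$ and $C'$ differ by one and $\psi\approx\psi'$.
\end{theorem}

Our last main result says that at the prime $2$ even the choice of coefficients is immaterial.

\begin{theorem}\label{two}
For $p=2$, the correspondences in Theorems \ref{AM}, \ref{all} and \ref{dade} commute with $\Gal(\Q^{\mathrm{ab}}/\Q)$. In particular, for $2$-blocks of solvable groups, Alperin's weight conjecture and Dade's conjecture remain true if one counts only the characters with a prescribed field of values over $\Q$.
\end{theorem}

For groups of odd order, a natural injection like that of Theorem \ref{all} is due to Navarro \cite{N03}. Puig \cite{P} parametrized the simple modules of $p$-solvable groups by weights, using multiplicity modules and Fong reduction, and we use both ideas. His bijection depends on the choice of a \emph{polarization}, that is, a coherent splitting of the central extensions attached to endo-permutation modules. Such splittings, whose existence goes back to Dade \cite{D80}, are also chosen in the known correspondences above the Glauberman correspondence \cite{T08,L,Ch}. Turull \cite{T13,T17} proved the Alperin--McKay and Dade conjectures for $p$-solvable groups with degree congruences, $p$-adic fields and Schur indices. So the counting consequences of Theorems \ref{AM} and \ref{dade} are known. What is new in them is that the correspondences are canonical and satisfy (i) and (ii). To our knowledge, the last sentence of Theorem \ref{two} is new even numerically.

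The main idea, developed in Section \ref{endo}, is to obtain an explicit splitting from Bouc's description of the Dade group. For odd $p$ this splitting is not multiplicative. However, it belongs to a family of splittings that is stable under Fong reduction, and this is enough for an induction. As a by-product we get a natural correspondence above the Glauberman correspondence in every finite group (Theorem \ref{above}). We make no claim about the counting conjectures outside the class of $p$-solvable groups.

\section{Endo-permutation modules}\label{endo}

\subsection{Notation and background}
Let $k$ be the residue field of $\overline{\Q}_p$ and let $Q$ be a finite $p$-group. Modules are finite-dimensional, and $V(Q)$ denotes the Brauer quotient of $V$. A $kQ$-module $V$ is \emph{endo-permutation} if $\End_k(V)$ is a permutation module. It is \emph{capped} if moreover it has an indecomposable summand with vertex $Q$. This summand, the cap, is unique up to isomorphism and has dimension $\pm1$ modulo $p$. The other indecomposable summands have dimension divisible by $p$. The caps $S_c$ are indexed by the Dade group $D(Q)$, and $S_{c+c'}$ is the cap of $S_c\otimes S_{c'}$, where it occurs once. We write $[V]$ for the class of $V$. See \cite[\S\S27--29]{Th} for these facts.

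A $kQ$-homomorphism $h:V\to V'$ is \emph{negligible} if $\mathrm{tr}(gh)=0$ for every $kQ$-homomorphism $g:V'\to V$. Negligible maps form a tensor ideal. The quotient category is semisimple, and its simple objects are the indecomposable modules of $p'$-dimension \cite{BC,EO}. We denote its morphism spaces by $\mathsf H(V,V')$ and put $A(V)=\mathsf H(V,V)$. Relative traces from proper subgroups are negligible. If $\Hom_k(V,V')$ is a permutation module, then $\mathsf H(V,V')$ is its Brauer quotient at $Q$.

We call $V$ \emph{admissible} if all its indecomposable summands of $p'$-dimension are endo-permutation. This property passes to duals, summands and tensor products. For admissible $V$ we have
$$A(V)=\prod_{c\in D(Q)}A_c(V),$$
where $A_c(V)$ is a matrix algebra whose degree is the multiplicity of $S_c$ in $V$. Let $1_c$ be its identity. Then $A_c(V)\otimes A_{c'}(V')$ is the corner of $A_{c+c'}(V\otimes V')$ cut out by $1_c\otimes1_{c'}$. A module for a group containing $Q$ is called admissible if its restriction to $Q$ is.

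Let $\mathcal S(Q)$ be the group of integer-valued functions on the subgroups of $Q$ which are constant on conjugacy classes and vanish at $Q$. Let $X$ be a non-empty finite $Q$-set with $X^Q=\emptyset$. Define $\omega_X\in\mathcal S(Q)$ by $\omega_X(U)=1$ if $X^U\neq\emptyset$ and $\omega_X(U)=0$ otherwise. The kernel $\Delta_X$ of the augmentation $kX\to k$ is a capped endo-permutation module. Finally, let $\Xi$ be the set of Galois classes of non-trivial irreducible real representations of $Q$, and put $d_\xi(U)=\dim\xi^U$ for $\xi\in\Xi$. Throughout the paper,
$$m=1\ \text{ if $p$ is odd},\qquad m=2\ \text{ if }p=2.$$

\begin{theorem}[Bouc, Bouc--Yal\c c\i n, tom Dieck]\label{bouc}
There is a homomorphism $\Psi:\mathcal S(Q)\to D(Q)$ with $\Psi(\omega_X)=[\Delta_X]$ for all $X$. Its image contains $mD(Q)$, and its kernel is generated by the functions $d_\xi$.
\end{theorem}

\begin{proof}
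The image is the subgroup generated by relative syzygies. By \cite{B06} this is $D(Q)$ for odd $p$, and the quotient of $D(Q)$ by it is elementary abelian for $p=2$. For the existence of $\Psi$, and the fact that its kernel consists of the Borel--Smith functions, see \cite{BY}. These functions are the dimension functions of virtual real representations \cite[III.5]{tD}.
\end{proof}

Consider rational-valued functions on the conjugacy classes of \emph{cyclic} subgroups of $Q$. By Artin's theorem, the constant $1$ and the $d_\xi$ form a basis of this space. For $f\in\mathcal S(Q)$, let $a_\xi(f)\in\Q$ be the coefficient of $d_\xi$ in the restriction of $f$ to cyclic subgroups. By Theorem \ref{bouc}, for each $c\in D(Q)$ and $t\in\Q^\Xi$ there is a unique $f=f(c,t)\in\mathcal S(Q)$ such that
\begin{equation}\label{window}
\Psi(f)=mc\qquad\text{and}\qquad t_\xi\le a_\xi(f)<t_\xi+1\quad\text{for all }\xi\in\Xi.
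\end{equation}
Inflating a function from a quotient of $Q$ preserves its coordinates at the inflated $\xi$, and gives coordinate zero at all other $\xi$.

\subsection{Cancelling the source}
Now let $Q$ be normal in a finite group $N$. Negative tensor powers mean powers of the dual. The next lemma is closely related to the construction of the Bouc homomorphism in \cite{GY}.

\begin{lemma}\label{relations}
Let $X_1,\dots,X_r$ be non-empty finite $N$-sets without $Q$-fixed points, and suppose that $\sum n_i\omega_{X_i}=0$ with $n_i\in\mathbb Z$. Then $E=\bigotimes\Delta_{X_i}^{\otimes n_i}$ is a permutation $kQ$-module, and $E(Q)$ is the trivial one-dimensional $kN$-module.
\end{lemma}

\begin{proof}
A homomorphism $N\to k^\times$ is determined by its values on $p'$-elements. So we may assume that $N=Q\langle x\rangle$ with $x$ a $p'$-element, and then $Q\in\Syl_p(N)$. Let $K_i$ be the complex $kX_i\to k$ in degrees $1$ and $0$, and let $K=\bigotimes K_i^{\otimes n_i}$. This is a bounded complex of $p$-permutation modules with homology $E$. For $U\le Q$, the homology of $K_i(U)$ is concentrated in degree $\omega_{X_i}(U)$. Hence that of $K(U)$ is concentrated in degree $0$.

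A map of $p$-permutation modules that is injective (respectively surjective) on all Brauer quotients is split \cite[\S6]{B98}. Removing contractible summands from both ends of $K$, we find that $E$ is a $p$-permutation module homotopy equivalent to $K$. Therefore $E(Q)\cong H_0(K(Q))=k$.
\end{proof}

Let $V$ be an admissible $kN$-module. Let $c\in D(Q)$ and $f\in\mathcal S(Q)$ be $N$-invariant, with $\Psi(f)=mc$. By triangularity, the functions $\omega_{N/U}$ with $U<Q$ generate the $N$-invariant part of $\mathcal S(Q)$. So we can write $f=\sum n_i\omega_{X_i}$ with $N$-sets $X_i$. Put $E_f=\bigotimes\Delta_{X_i}^{\otimes n_i}$, a $kN$-module defined over $\mathbb F_p$. If $E_f'$ comes from another expression for $f$, or from the same one, then $\mathsf H(E_f,E_f')$ is the trivial one-dimensional module, by Lemma \ref{relations}. In particular $E_f\cong S_{mc}$ in the quotient category. It follows that
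\begin{equation}\label{mult}
1_c^{\otimes m}\,\mathsf H(E_f,V^{\otimes m})
\end{equation}
is the simple module of $A_c(V)^{\otimes m}$ (or zero if $A_c(V)=0$). It has a compatible action of $N/Q$, which does not depend on the expression for $f$.

There is a unique homomorphism $\rho:N/Q\to A_c(V)^\times$ such that $n$ acts on \eqref{mult} as $\rho(n)^{\otimes m}$. This is clear for $m=1$. For $m=2$, the element $n$ acts on $A_c(V)$ as conjugation by some unit $a$. So it acts on \eqref{mult} as a scalar multiple of $a\otimes a$, and scalars have unique square roots in characteristic $2$. We write $V(c,f)$ for the simple $A_c(V)$-module, with $N$ acting through $\rho$.

This construction is compatible with automorphisms of $k$ and with passing to direct summands of $V$. It is also compatible with pulling back $V$, $c$ and $f$ along a homomorphism $N'\to N$ that maps a normal $p$-subgroup onto $Q$, since the sets $X_i$ can be pulled back too. Taking $E_{f+f'}=E_f\otimes E_{f'}$ and tensoring morphisms gives
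\begin{equation}\label{tensor}
(1_c\otimes1_{c'})\cdot(V\otimes V')(c+c',f+f')\ \cong\ V(c,f)\otimes V'(c',f').
\end{equation}

\begin{definition}
For an admissible $kN$-module $V$ and an $N$-invariant $t\in\Q^\Xi$, put
$$V^{[t]}=\bigoplus_{c\in D(Q)/N}\Ind_{N_c}^N V\bigl(c,f(c,t)\bigr),\qquad V^\natural=V^{[0]},$$
where $N_c$ is the stabilizer of $c$. If $V$ is a module for a group $G\ge Q$, we apply this with $N=\N_G(Q)$.
\end{definition}

Thus $V^{[t]}$ is the direct sum of the simple $A(V)$-modules, with a compatible action of $N/Q$. Only $V^\natural$ enters our correspondences. The other values of $t$ are needed for the induction in Theorem \ref{simple}.

\begin{proposition}\label{props}
Let $V$ and $V'$ be admissible $kN$-modules and let $t$ be $N$-invariant.
\begin{itemize}
\item[(a)] The construction $V\mapsto V^{[t]}$ commutes with direct sums and with automorphisms of $k$. It commutes with pull-back along homomorphisms that map a normal $p$-subgroup isomorphically onto $Q$, and so with restriction to subgroups containing $Q$.
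\item[(b)] Each $x\in\C_N(Q)$ acts on $V^{[t]}$ as its image in $A(V)$ does.
\item[(c)] Let $U$ be a $kN$-module that is capped endo-permutation on $Q$. Then $(U\otimes V)^{[t]}\cong U^\natural\otimes V^{[t']}$, where $t'$ is $N$-invariant and depends only on $t$ and $U$.
\item[(d)] Let $R\le Q$ be normal in $N$, let $V$ be inflated from a module $\bar V$ for $N/R$, and let $\bar t$ be the restriction of $t$ to the representations of $Q/R$. Then $V^{[t]}\cong\bar V^{[\bar t]}\otimes\nu$, where $\nu$ is one-dimensional, depends only on $t$ and $R$, and is trivial if $t=0$.
\item[(e)] If $p=2$, then $(V\otimes V')^\natural\cong V^\natural\otimes V'^\natural$.
\item[(f)] Suppose that $Q\in\Syl_p(G)$, $N=\N_G(Q)$ and $Q\le H\le G$. If $Y$ is an admissible $kH$-module, then $\Ind_H^GY$ is admissible and $(\Ind_H^GY)^{[t]}\cong\Ind_{N\cap H}^NY^{[t]}$.
\end{itemize}
\end{proposition}

\begin{proof}
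(a) This follows from the remarks before \eqref{tensor}. Note that $f(c,t)$ depends on $c$ only through $mc$, which is fixed by all automorphisms of $k$.

(b) The group $\C_N(Q)$ fixes every $c$. Its two actions on $V(c,f)$ differ by a linear character, so we may assume that $x$ is a $p'$-element and that $N=Q\times\langle x\rangle$. Then $E_f$ can be built from sets on which $x$ acts trivially, and the claim is clear.

(c) Put $f_0=f([U],0)$ and $t'_\xi=t_\xi-a_\xi(f_0)$. Then $f([U]+c,t)=f_0+f(c,t')$ for all $c$, and \eqref{tensor} applies.

(d) Put $g=\sum\lceil t_\xi\rceil d_\xi$, the sum being over those $\xi$ which are not inflated from $Q/R$. If $c$ is inflated from $\bar c$, then $f(c,t)$ is the sum of $g$ and the inflation of $f(\bar c,\bar t)$. Apply \eqref{tensor} with $V'=k$, and take $\nu=k(0,g)$.

(e) If $g\in\ker\Psi$, then the line $\mathsf H(E_g,k)$ is defined over $\mathbb F_2$, so $k(0,g)$ is trivial. By \eqref{tensor}, $V(c,f)$ is therefore independent of $f$. Both sides of (e) are direct sums of subspaces indexed by pairs $(c,c')$ and permuted by $N$. The stabilizer of $(c,c')$ acts on the two subspaces in the same way, again by \eqref{tensor}.

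(f) By the theorems of Mackey and Sylow, the restriction of $\Ind_H^GY$ to $N$ is the sum of $V=\Ind_{N\cap H}^NY$ and of modules induced from subgroups not containing $Q$. The latter vanish in the quotient category. As a $kQ$-module, $V$ is the sum of the conjugates $nY$ for $n\in N/(N\cap H)$, so it is admissible. The projections $e_n$ onto these conjugates are permuted by $N$. Hence $V^{[t]}=\bigoplus e_nV^{[t]}$ is induced from $e_1V^{[t]}\cong Y^{[t]}$.
\end{proof}

\subsection{Above the Glauberman correspondence}
Let $K$ be a normal $p'$-subgroup of a finite group $G$, let $\theta\in\Irr(K)$ be $G$-invariant, and let $Q\le G$ be a $p$-subgroup. The Glauberman correspondent $\theta'\in\Irr(\C_K(Q))$ is characterized by $\Br_Q(e_\theta)=e_{\theta'}$.

\begin{lemma}\label{glau}
Let $U$ be a $kG$-module whose restriction to $K$ affords $\theta$. Then $U$ is capped endo-permutation on $Q$, and the restriction of $U^\natural$ to $\C_K(Q)$ affords $\theta'$.
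\end{lemma}

\begin{proof}
The algebra $\End_k(U)=kKe_\theta$ is a summand of the permutation $kQ$-module $kK$. Hence $A(U)=k\C_K(Q)e_{\theta'}$. Now use Proposition \ref{props}(b).
\end{proof}

The obstruction to extending $\theta$ to $G$ has order prime to $p$. So there is a central extension $\hat G$ of $G$ by a $p'$-group $Z$, in which $K$ lifts to a normal subgroup, such that $\theta$ has an extension $\hat\theta$ to $\hat G$. Since $p\nmid\theta(1)$, we can arrange that $\det\hat\theta$ has $p'$-order. We call $(\hat G,\hat\theta)$ a \emph{cover} for $\theta$, and we identify $p$-subgroups of $G$ with their unique lifts to $\hat G$.

\begin{theorem}\label{above}
Let $G$, $K$, $\theta$ and $Q$ be as above, and suppose that $KQ\unlhd G$. There is a natural bijection $\chi\mapsto\chi'$ from $\Irr(G\,|\,\theta)$ onto $\Irr(\N_G(Q)\,|\,\theta')$, and $\chi\approx\chi'$.
\end{theorem}

\begin{proof}
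Take a cover, put $\hat N=\N_{\hat G}(Q)$, and let $U$ be the reduction of $\hat\theta$ modulo $p$. By Lemma \ref{glau}, $U^\natural$ extends $\theta'$. The obstruction to extending $\theta'$ in characteristic zero has $p'$-order and vanishes modulo $p$, so it vanishes. The linear characters of $\hat N/\C_K(Q)$ of $p'$-order act regularly on the modular extensions of $\theta'$, and also on the ordinary extensions whose determinant has $p'$-order. So exactly one ordinary extension $\hat\theta'$ of this kind lifts $U^\natural$.

We have $\hat G/K\cong\hat N/\C_K(Q)$ by the Frattini argument, and $\hat\theta$ and $\hat\theta'$ lie over the same character $\zeta$ of $Z$ by Proposition \ref{props}(b). By Gallagher's theorem, $\hat\theta\eta\mapsto\hat\theta'\eta_{\hat N}$ is a bijection between the required sets, where $\eta$ runs over $\Irr(\hat G/K\,|\,\zeta^{-1})$.

Any two covers can be pulled back to their fibre product over $G$. There the two extensions of $\theta$ differ by a linear character of $p'$-order, and the two extensions of $\theta'$ differ by the same character. So the bijection is independent of the cover, and it is natural by Proposition \ref{props}(a). Finally, $\chi\approx\chi'$ because $|K|\equiv|\C_K(Q)|$ and $\theta(1)\equiv\pm\theta'(1)$ modulo $p$.
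\end{proof}

\section{$p$-solvable groups}

In this section $G$ is $p$-solvable. We first treat simple modules of $p'$-dimension, and then reach all irreducible characters by Clifford theory.

\subsection{Simple modules of $p'$-dimension}
Let $P\in\Syl_p(G)$ and $N=\N_G(P)$. We apply Section \ref{endo} with $Q=P$.

\begin{theorem}\label{simple}
Every simple $kG$-module $V$ of $p'$-dimension is admissible. For each $N$-invariant $t$, the map $V\mapsto V^{[t]}$ is a bijection from these modules onto the simple $kN$-modules, up to isomorphism. Moreover $\dim V\equiv\pm\dim V^{[t]}\pmod p$.
\end{theorem}

\begin{proof}
We prove the first two assertions, for all $t$ at once, by induction on $|G:O_{p'}(Z(G))|$.

\step{Step 1.} \emph{We may assume that $K=O_{p'}(G)$ is not central.}

If $R=O_p(G)>1$, then all simple modules of $G$ and of $N$ are inflated from $G/R$ and $N/R$. The result follows by induction and Proposition \ref{props}(d), since tensoring with $\nu$ permutes the simple $kN$-modules. If $R=1$ and $K$ is central, then $G=K$ by the Hall--Higman lemma, and $V^{[t]}=V$.

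\step{Step 2.} \emph{Reduction to the modules over an invariant character of $K$.}

Each $V$ lies over a $P$-invariant $\theta\in\Irr(K)$, unique up to $N$-conjugacy. The Glauberman correspondence is $N$-equivariant. So each simple $kN$-module lies over $\theta'$ for a unique $N$-orbit of such $\theta$, and if $T=G_\theta$, then $N\cap T$ is the stabilizer of $\theta'$ in $N$. By the Clifford correspondence and Proposition \ref{props}(f), it is enough to prove the assertions for the $kT$-modules over $\theta$ and the $k[N\cap T]$-modules over $\theta'$.

\step{Final Step.}
Take a cover $(\hat T,\hat\theta)$, with central subgroup $Z$. Let $U$ be the reduction of $\hat\theta$, and let $Z$ act on $U$ by $\zeta$. The $kT$-modules in question are the $U\otimes Y$, where $Y$ runs over the simple $k[\hat T/K]$-modules of $p'$-dimension lying over $\zeta^{-1}$. Since $|T:K|<|G:O_{p'}(Z(G))|$, the inductive hypothesis applies to $\hat T/K$. So $U\otimes Y$ is admissible, and by Lemma \ref{glau} and Proposition \ref{props}(a),(c),
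$$(U\otimes Y)^{[t]}\cong U^\natural\otimes Y^{[t']}$$
with $t'$ independent of $Y$. By induction and Proposition \ref{props}(b), $Y^{[t']}$ runs exactly once over the simple modules of $\N_{\hat T}(P)/\C_K(P)$ lying over $\zeta^{-1}$. As $U^\natural$ extends $\theta'$, the right-hand side runs exactly once over the simple $k[N\cap T]$-modules lying over $\theta'$.

Since $V^{[t]}$ is simple, the classes $c$ occurring in $V$ form a single $N$-orbit. Thus $\dim V\equiv\dim S_c\cdot\dim V^{[t]}\pmod p$, which gives the last assertion.
\end{proof}

\begin{example}
Let $G=\mathrm{GL}_2(3)$ and $p=3$. Here $\Xi$ has one element, $a_\xi(f)=f(1)/2$ and $|D(P)|=2$. For $c\neq0$ we get $f(c,0)=\omega_X$, where $X$ consists of the three lines of $\mathbb F_3^2$ not fixed by $P$. The socle of $\Delta_X$ is trivial. So for the natural module and its dual, $V^\natural$ is the highest weight line $V^P$. Which faithful character of degree $2$ reduces to the natural module depends on the prime of $\Q(\sqrt{-2})$ above $3$. Using the interval $(-1,0]$ in place of $[0,1)$ in \eqref{window} would give the lowest weight instead. This convention is fixed once, for all groups and all primes.
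\end{example}

\begin{lemma}\label{normal}
Let $V$ be a simple $kG$-module of $p'$-dimension, let $M\unlhd G$, and let $X$ be a $P$-invariant simple constituent of $V_M$. Let $\tilde X$ be the unique extension of $X$ to $MP$. Then $\tilde X^\natural$ is a constituent of the restriction of $V^\natural$ to $\N_{MP}(P)$.
\end{lemma}

\begin{proof}
The $X$-homogeneous component of $V$ is a summand of $V_{MP}$ of $p'$-dimension. So $V_{MP}$ has a summand $\tilde X\otimes Y$, where $Y$ is an indecomposable module of $p'$-dimension for $\bar P=MP/M$. Now $Y$ is a summand of the admissible module $\tilde X^*\otimes(\tilde X\otimes Y)$, so it is endo-permutation. Let $c'\in D(P)$ be its class, and let $c\in D(P)$.

Choose $g$ inflated from $\bar P$ with $\Psi(g)=mc'$. Adding suitable multiples of the inflated $d_\xi$, we can arrange that $f(c,0)+g=f(c+c',0)$. The one-dimensional module $Y(c',g)$ is pulled back from $\bar P$, so it is trivial. By \eqref{tensor}, $(\tilde X\otimes Y)^\natural\cong\tilde X^\natural$. The lemma follows from Proposition \ref{props}(a).
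\end{proof}

\subsection{The correspondence $\chi\mapsto\chi^*$}
We use Gajendragadkar's special characters, for which we refer to \cite{I18}. We need the following facts.
\begin{itemize}
\item[(S1)] If $\alpha$ is $p'$-special and $\beta$ is $p$-special, then $\alpha\beta$ is irreducible and determines $\alpha$ and $\beta$. Such products are called \emph{factorable}. The irreducible constituents of a special character on a normal subgroup are special of the same kind.
\item[(S2)] Restriction to a subgroup of $p'$-index maps $p$-special characters injectively to $p$-special characters. Reduction modulo $p$ is a bijection from the $p'$-special characters onto the irreducible Brauer characters of $p'$-degree.
\item[(S3)] Suppose that $M\unlhd M'$, that $M'/M$ is a $p$-group or a $p'$-group, and that $\theta\in\Irr(M)$ is factorable. Then either all members of $\Irr(M'\,|\,\theta)$ are factorable or none is.
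\end{itemize}
If $\alpha$ is $p'$-special with reduction $V$, we write $\alpha^\natural$ for the character of the $p'$-group $\N_G(P)/P$ that lifts $V^\natural$.

We recall the \emph{normal nucleus} of $\chi\in\Irr(G)$ from \cite{N02}. There is a unique largest normal subgroup $M(\chi)$ on which the constituents of $\chi$ are factorable. If $M(\chi)=G$, the nucleus is $(G,\chi)$. Otherwise let $\theta$ be a constituent of $\chi_{M(\chi)}$. Then $G_\theta<G$, and a nucleus of $\chi$ is by definition a nucleus of the Clifford correspondent $\chi_\theta\in\Irr(G_\theta)$. One obtains a pair $(W,\alpha\beta)$, unique up to conjugacy, with $\alpha\beta$ factorable and $(\alpha\beta)^G=\chi$. The vertex of $\chi$ is $(Q,\beta_Q)$, where $Q\in\Syl_p(W)$.

\begin{definition}
With this notation,
$$\chi^*=\bigl(\alpha^\natural\,\beta_{\N_W(Q)}\bigr)^{\N_G(Q)}.$$
\end{definition}

The triple $(W,\alpha\beta,Q)$ is unique up to conjugacy, so $\chi^*$ depends only on $\chi$ and $Q$. The construction is natural by Proposition \ref{props}(a).

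\begin{proposition}\label{inj}
The character $\chi^*$ is irreducible, and $\chi\mapsto\chi^*$ is injective on $\Irr(G\,|\,Q)$.
\end{proposition}

\begin{proof}
Let $M\unlhd G$ with $Q\cap M\in\Syl_p(M)$. Let $\mathcal F(M)$ be the set of factorable characters $\theta=\mu\nu$ of $M$ whose $p'$-special factor $\mu$ is $Q$-invariant. Extend the reduction of $\mu$ to $MQ$, apply $\natural$, restrict to $\N_M(Q)$ and lift. This gives a character $\mu^\natural$ of $\N_M(Q)/(Q\cap M)$. By Theorem \ref{simple} for $MQ$, it is irreducible and determines $\mu$. Put $\theta^\dagger=\mu^\natural\nu_{\N_M(Q)}$. By (S2) and Gallagher's theorem, $\theta\mapsto\theta^\dagger$ is an injection $\mathcal F(M)\to\Irr(\N_M(Q))$. It is $\N_G(Q)$-equivariant.

Suppose that $M\unlhd G$ and $M\le M(\chi)$. Then $M\le W$ by the construction of the nucleus, so $Q\cap M\in\Syl_p(M)$. Since $p\nmid\alpha(1)$, some constituent $\theta$ of $(\alpha\beta)_M$ lies in $\mathcal F(M)$. For any such $\theta$, Lemma \ref{normal} shows that
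\begin{equation}\label{under}
\theta^\dagger\ \text{ lies under }\ \alpha^\natural\beta_{\N_W(Q)}.
\end{equation}
We now argue by induction on $|G|$.

\step{Step 1.} \emph{Irreducibility.}

Let $M=M(\chi)$. If $M=G$, then $\chi^*=\chi^\dagger$. Otherwise let $\theta$ be the constituent of $\chi_M$ used to construct $W$, and let $T=G_\theta$. Then $\theta$ is the only constituent of $(\alpha\beta)_M$, and $\N_T(Q)$ is the stabilizer of $\theta^\dagger$ in $\N_G(Q)$. By induction $(\chi_\theta)^*$ is irreducible, and it lies over $\theta^\dagger$ by \eqref{under}. So it induces irreducibly to $\N_G(Q)$, and it is the Clifford correspondent of $\chi^*$ over $\theta^\dagger$.

\step{Step 2.} \emph{If $\chi_1^*=\chi_2^*$, then $M(\chi_1)=M(\chi_2)$.}

Put $M=M(\chi_1)\cap M(\chi_2)$. By \eqref{under} there are $\theta_i\in\mathcal F(M)$ under $\chi_i$ such that $\theta_i^\dagger$ lies under $\chi_i^*$. By Clifford's theorem the $\theta_i^\dagger$ are $\N_G(Q)$-conjugate, and hence so are the $\theta_i$. Thus $\chi_1$ and $\chi_2$ have the same constituents on $M$. If $M<M(\chi_1)$, choose a chief factor $M'/M$ of $G$ with $M'\le M(\chi_1)$. Then (S3) gives $M'\le M(\chi_2)$, a contradiction. So $M=M(\chi_1)$, and by symmetry $M=M(\chi_2)$.

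\step{Final Step.}
If $M=G$, then $\chi_1^\dagger=\chi_2^\dagger$ and we are done. Otherwise take for $\theta_i$ the constituent used to construct the nucleus of $\chi_i$. After conjugating one nucleus by an element of $\N_G(Q)$, we have $\theta_1=\theta_2=\theta$. By Step 1, $((\chi_1)_\theta)^*=((\chi_2)_\theta)^*$. By induction $(\chi_1)_\theta=(\chi_2)_\theta$, so $\chi_1=\chi_2$.
\end{proof}

Below we often use that an irreducibly induced character lies in the induced block \cite[Corollary 6.2]{N98}.

\begin{proposition}\label{blocks}
We have $\chi\approx\chi^*$, and the block of $\chi^*$ induces to the block of $\chi$.
\end{proposition}

\begin{proof}
The ratio in the definition of $\approx$ equals $|W:\N_W(Q)|\,\alpha^\natural(1)/\alpha(1)$. So the first claim follows from Sylow's theorem and Theorem \ref{simple}.

Next let $H$ be $p$-solvable, let $\eta\in\Irr(H)$ have $p'$-degree, and let $\gamma\in\Irr(H)$ be $p$-special with $\eta\gamma$ irreducible. We claim that $\eta$ and $\eta\gamma$ lie in the same block. They lie over a common character of $O_{p'}(H)$, whose stabilizer $T$ has $p'$-index. If $T=H$, Fong's theorem \cite[Theorem 10.20]{N98} applies. Otherwise $\eta=\eta_0^H$ and $\eta\gamma=(\eta_0\gamma_T)^H$ with $\eta_0\in\Irr(T)$, and the claim follows by induction.

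By this claim, applied to $W$ and $\N_W(Q)$, and by transitivity of block induction, it remains to show that the block of $\alpha^\natural$ induces to that of $\alpha$. Let $V$ be the reduction of $\alpha$ and let $z\in Z(kW)$. Then $z-\Br_Q(z)$ is a sum of relative traces from proper subgroups of $Q$, so $z$ and $\Br_Q(z)$ have the same image in $A(V)$. By Proposition \ref{props}(b), $\Br_Q(z)$ acts on $V^\natural$ by the scalar by which $z$ acts on $V$, as required.
\end{proof}

\begin{proposition}\label{schur}
The characters $\chi$ and $\chi^*$ have the same field of values $F$ over $\Q_p$, and they define the same element of the Brauer group of $F$.
\end{proposition}

\begin{proof}
The fields agree by naturality and Proposition \ref{inj}. Let $L/F$ be a finite Galois extension, so large that all the modules below are defined over $L$ or its residue field, and let $\Gamma=\Gal(L/F)$.

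We recall the descent obstruction. Let $\Sigma$ be an extension of $\Gamma$ by a finite group $H$. Let $Y$ be an absolutely simple $LH$-module that is stable under $\Sigma$, acting on $H$ and on scalars. Choose semilinear intertwining maps $y_s$ for $s\in\Sigma$, with $y_{hs}=hy_s$ for $h\in H$. The scalars $y_sy_{s'}y_{ss'}^{-1}$ define a class $u_Y\in H^2(\Gamma,L^\times)$. This class is multiplicative in irreducible tensor products, and is unchanged by irreducible induction and restriction. For $\Sigma=H\times\Gamma$ it is the Brauer class of $Y$.

Let $\Sigma$ be the stabilizer of $(W,\alpha\beta)$ in $G\times\Gamma$, and let $\Sigma'$ be the stabilizer of $Q$ in $\Sigma$. Since $(\alpha\beta)^G$ is irreducible and the nucleus is unique up to conjugacy, these are extensions of $\Gamma$ by $W$ and by $\N_W(Q)$. The Brauer classes of $\chi$ and $\chi^*$ are then $u_\alpha u_\beta$ and $u_{\alpha^\natural}u_\beta$.

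The characters $\alpha$ and $\alpha^\natural$ are irreducible modulo $p$. So their lattices are unique up to scalars, and we may take the $y_s$ to preserve them. Then $u_\alpha$ and $u_{\alpha^\natural}$ lie in $H^2(\Gamma,\mathcal O_L^\times)$. Taking determinants shows that both have order prime to $p$.

Let $V$ be the reduction of $\alpha$, let $c$ be a class occurring in $V$, and let $f=f(c,0)$. The simple module $V^\natural$ is induced from $V(c,f)$. So the reduction of $u_{\alpha^\natural}$ can be computed from $V(c,f)$ and the stabilizer $\Sigma'_c$, which maps onto $\Gamma$. The image of $\Sigma'_c$ in $\N_G(Q)$ fixes $mc$, hence $f$, and we build $E_f$ over $\mathbb F_p$ as a module for this image. The maps $y_s$ for $V$ now give semilinear maps on \eqref{mult}, whose cocycle is the reduction of $u_\alpha^m$. As in the definition of $\rho$, they are scalar multiples of the $m$-th tensor powers of intertwining maps for $V(c,f)$. Hence $u_\alpha^m$ and $u_{\alpha^\natural}^m$ have the same reduction. The principal units form a pro-$p$ group and $m$ is a power of $p$. So $u_\alpha/u_{\alpha^\natural}$ has $p$-power order, and is therefore trivial.
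\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Only the statement about weights remains. By \cite{N02}, reduction modulo $p$ is a bijection onto $\IBr(G)$ from the set of characters with a vertex of the form $(Q,1_Q)$. For such a $\chi$ we have $\beta=1$. So $\chi^*$ is a character of $\N_G(Q)/Q$ of defect zero, and $(Q,\chi^*)$ is a weight. By Propositions \ref{inj} and \ref{blocks} we obtain a block-preserving injection from $\IBr(G)$ to the set of classes of weights. The two sets have the same size \cite{IN}.
\end{proof}

\subsection{Induction and restriction}
Let $\chi\in\Irr_0(B)$. By Proposition \ref{blocks}, $Q$ lies in a defect group $D$ of $B$. On the other hand, the $p$-part of $|G|/\chi(1)$ equals both $|D|$ and $|Q|/\beta(1)$. So $Q=D$ and $\beta$ is linear. It follows that $\chi^*\in\Irr_0(b)$. The map $\Irr_0(B)\to\Irr_0(b)$ is injective, hence bijective by \cite{OW}. This proves Theorem \ref{AM} except for (i) and (ii).

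For these we assume that $p$ is odd and use two results of Isaacs \cite{I86}.
\begin{itemize}
\item[(S4)] An irreducible restriction of a $p'$-special character is $p'$-special. If $p$ is odd, $H\le G$ has $p'$-index, $\eta\in\Irr(H)$ and $\eta^G$ is irreducible, then $\eta$ is $p'$-special if and only if $\eta^G$ is.
\end{itemize}
Note also that if $\eta^G$ is irreducible of height zero, then $\eta$ has height zero, and a defect group of its block is one for $\eta^G$. This follows by comparing defects. The next result says that the nucleus may be replaced by any inducing pair of the same shape.

\begin{proposition}\label{anypair}
Let $p$ be odd and let $\chi\in\Irr(G)$ have height zero. Suppose that $\chi=(\alpha\beta)^G$, where $\alpha$ is a $p'$-special character of $U\le G$ and $\beta$ is a linear character of $U$ of $p$-power order. If $D\in\Syl_p(U)$, then $D$ is a defect group for $\chi$ and $\chi^*=(\alpha^\natural\beta_{\N_U(D)})^{\N_G(D)}$.
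\end{proposition}

\begin{proof}
The first claim holds by the preceding remark. Let $M=M(\chi)$. Since $D$ is a Sylow $p$-subgroup of a nucleus of $\chi$, we have $D\cap M\in\Syl_p(M)$. We use induction on $|G|$.

\step{Step 1.} \emph{We may assume that $M\le U$.}

Otherwise let $M_0$ be the core of $U\cap M$ in $G$, and let $M_1/M_0$ be a chief factor of $G$ with $M_1\le M$. If it were a $p$-group, then $M_1\le M_0D\le U$. So it is a $p'$-group.

A constituent of $(\alpha\beta)_{M_0}$ has $p$-special factor $\beta_{M_0}$, and lies under a factorable constituent of $\chi_{M_1}$. By (S1) and (S2), $\beta_{M_0}$ therefore has a unique extension $\beta_1$ to $M_1$ of $p$-power order. By uniqueness, $\beta_1$ is $U$-invariant and agrees with $\beta$ on $U\cap M_1$. So $\beta$ extends to a linear character $\tilde\beta$ of $\tilde U=UM_1$ of $p$-power order.

Put $\tilde\alpha=\alpha^{\tilde U}$. Then $(\tilde\alpha\tilde\beta)^G=\chi$, so $\tilde\alpha$ is irreducible, and it is $p'$-special by (S4). By Proposition \ref{props}(f), replacing $(U,\alpha,\beta)$ by $(\tilde U,\tilde\alpha,\tilde\beta)$ does not change the right-hand side of our formula. We repeat this until $M\le U$.

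\step{Final Step.}
If $M=G$, the formula is the definition of $\chi^*$. Otherwise choose a $D$-invariant constituent $\mu$ of $\alpha_M$, and put $\theta=\mu\beta_M$ and $T=G_\theta<G$. Then $U\cap T$ is the stabilizer of $\mu$ in $U$. The Clifford correspondent $\alpha_0$ of $\alpha$ over $\mu$ is $p'$-special by (S4), and $(\alpha_0\beta_{U\cap T})^T=\chi_\theta$. By induction the formula holds for $\chi_\theta$ and this pair. Now induce to $\N_G(D)$ and apply Proposition \ref{props}(f).
\end{proof}

\begin{proof}[Proof of Theorem \ref{AM}(i) and (ii)]
For (i), apply Proposition \ref{anypair} to a nucleus of $\eta$.

For (ii), let $(W,\alpha\beta)$ be a nucleus of $\chi$ with $D\le W$, and put $U=W\cap H$. Since $\chi_H$ is irreducible, $G=WH$ and $\chi_H=(\alpha_U\beta_U)^H$. So $\alpha_U$ is irreducible, and it is $p'$-special by (S4). By Propositions \ref{anypair} and \ref{props}(a), $(\chi_H)^*$ is induced from the restriction of $\alpha^\natural\beta_{\N_W(D)}$ to $\N_U(D)$.

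By Mackey's formula it remains to check that $\N_G(D)=\N_W(D)\N_H(D)$. If $wh$ normalizes $D$, with $w\in W$ and $h\in H$, then $D^w=D^{h^{-1}}\le U$. Hence $D^{wu}=D$ for some $u\in U$, and $wh=(wu)(u^{-1}h)$ has the required form.
\end{proof}

\begin{example}
No family of McKay bijections for all finite groups can satisfy (ii). Indeed, the two characters of degree $2$ of $\mathrm{SL}_2(5)$ have the same irreducible restriction to a Sylow $3$-normalizer.
\end{example}

\subsection{Chains of $p$-subgroups}
The cancellation used here is the familiar one (compare \cite{KR,R}). Theorem \ref{above} makes it free of choices.

\begin{proof}[Proof of Theorem \ref{dade}]
We use induction on $|G|$. Let $K=O_{p'}(G)$, let $\theta\in\Irr(K)$ be covered by $B$, and let $T=G_\theta$. Let $B_\theta$ be the Fong--Reynolds correspondent of $B$, whose idempotent is $e_Be_\theta$. If $C$ is a chain with largest term $Q$, then $G_C\cap K=\C_K(Q)$.

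\step{Step 1.} \emph{We may assume that $T=G$.}

The idempotent $\Br_Q(e_B)$ is the sum of the $\Br_Q(e_Be_\tau)=\Br_Q(e_B)e_{\tau'}$, where $\tau$ runs over the $Q$-invariant conjugates of $\theta$. So if $(C,\psi)$ represents an element of $\mathcal C(B)$, then $\psi$ lies over $\tau'$ for such a $\tau$, unique up to $G_C$-conjugacy. After conjugating we have $\tau=\theta$. Then $C$ is a chain of $T$, and $T_C$ is the stabilizer of $\theta'$ in $G_C$. The Clifford correspondence therefore gives a bijection $\mathcal C(B_\theta)\to\mathcal C(B)$, which preserves the length of $C$ and the number $|G_C|/\psi(1)$.

If $T<G$, we transport the involution of $\mathcal C(B_\theta)$ along this bijection. That involution commutes with isomorphisms, so the result does not depend on the choice of $\theta$.

\step{Final Step.}
Now $e_B=e_\theta$ by Fong's theorem. So the condition on $\psi$ is just that it lies over $\theta'$. Every chain $\bar C$ of $p$-subgroups of $G/K$ lifts to a chain $C$ of $G$, unique up to $K$-conjugacy, and its stabilizer is $G_CK/K$. Theorem \ref{above}, applied to the groups $G_CK$, identifies $\mathcal C(B)$ naturally with the set of classes of pairs $(\bar C,\chi)$, where $\chi\in\Irr(G_CK\,|\,\theta)$.

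Since $B$ has positive defect, $R=O_p(G/K)>1$. Let $\bar P_i$ be the largest term of $\bar C$ not containing $R$. Delete $\bar P_iR$ from $\bar C$ if it is a term, and insert it otherwise. This operation is an involution, changes the length by one, and preserves the stabilizer. Keeping $\chi$ fixed, we obtain the required involution.
\end{proof}

\section{Solvable groups and the prime $2$}

Now let $p=2$, so that $p$-solvable groups are solvable by the Feit--Thompson theorem. We regard $\natural$ as a rule that assigns to each solvable group $G$, each $P\in\Syl_2(G)$ and each $\varphi\in\IBr(G)$ of odd degree a character $\varphi^\natural\in\Irr(\N_G(P)/P)$. We derive Theorem \ref{two} from a characterization of this rule.

\begin{theorem}\label{unique}
The rule $\natural$ is the only such rule with the following properties.
\begin{itemize}
\item[(1)] If $P\unlhd G$, then $\varphi^\natural=\varphi$.
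\item[(2)] It commutes with pull-back along epimorphisms.
\item[(3)] It commutes with irreducible induction from, and irreducible restriction to, subgroups containing $P$.
\item[(4)] If $\varphi_1\varphi_2$ is irreducible, then $(\varphi_1\varphi_2)^\natural=\varphi_1^\natural\varphi_2^\natural$.
\end{itemize}
\end{theorem}

\begin{proof}
The properties hold by Proposition \ref{props}. Let $\sharp$ be a second rule that has them. We show that $\varphi^\sharp=\varphi^\natural$ by induction, first on $\varphi(1)$ and then on $|G|$. For linear $\varphi$ this follows from (1) and (2). So let $\varphi(1)>1$, and write $N=\N_G(P)$.

\step{Step 1.} \emph{Reduction to a symplectic situation.}

By (2) and (3) we may assume that $\varphi$ is faithful and primitive. Then $O_2(G)=1$, and abelian normal subgroups of $G$ are cyclic and central. So the Fitting subgroup contains a minimal non-abelian normal subgroup $E$ of $G$. This is a $q$-group for an odd prime $q$. Its centre $Z$ is central in $G$, and commutators make $\bar E=E/Z$ a symplectic space over $\mathbb F_q$.

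Write $\varphi_E=e\theta$, where $\theta$ is irreducible and non-linear. On a cover for $\theta$, the character $\varphi$ is a product of irreducible Brauer characters of degrees $\theta(1)$ and $e$. By (2), (4) and induction we may assume that $e=1$. By (3) we may then assume that $G=EN$, so that $[E,P]\unlhd G$. If $[E,P]<E$, then $[E,P]$ is central, hence trivial by coprime action, and (1) applies. So we may assume that $[E,P]=E$, and then $\C_E(P)=Z$.

\step{Final Step.}
Let $J=E^4\rtimes N$, with $N$ acting diagonally, so that $\N_J(P)=Z^4\times N$. Define epimorphisms $\pi_i:J\to G$ by $(x_1,\dots,x_4)n\mapsto x_in$. The product $\Phi=\prod_{i=1}^4\varphi\circ\pi_i$ is irreducible, even on $E^4$.

The form $x_1^2+\dots+x_4^2$ on $\mathbb F_q^4$ has a totally isotropic plane $I$. Then $\bar E\otimes I$ is an $N$-invariant Lagrangian subspace of $\bar E^4=\bar E\otimes\mathbb F_q^4$. Its preimage in $E^4$ is normal in $J$, and the restriction of $\Phi$ to it is a sum of distinct linear characters. So $\Phi$ is induced from a linear character of a subgroup of odd index. By (3), $\Phi^\sharp=\Phi^\natural$.

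Restricting to $N$ and using (2) and (4), we get $(\varphi^\sharp)^4=(\varphi^\natural)^4$. This character is irreducible, so $\varphi^\sharp$ and $\varphi^\natural$ are linear. They have odd order, and therefore they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Let $\sigma\in\Gal(\Q^{\mathrm{ab}}/\Q)$. By (S2), $\sigma$ permutes the irreducible Brauer characters of odd degree of any solvable group. The rule $\varphi\mapsto((\varphi^\sigma)^\natural)^{\sigma^{-1}}$ has properties (1)--(4). So $\natural$ commutes with $\sigma$, by Theorem \ref{unique}. The construction of the nucleus also commutes with $\sigma$. Hence $(\chi^\sigma)^*=(\chi^*)^\sigma$, which settles the case of Theorems \ref{AM} and \ref{all}.

In the proof of Theorem \ref{above}, the extension $\hat\theta'$ is determined by its values at the elements $x\in\hat N$ of odd order. By Proposition \ref{props}(a), this value is $\varphi^\natural(x)$, where $\varphi$ is the reduction of $\hat\theta$ on the solvable group $KQ\langle x\rangle$, which has Sylow $2$-subgroup $Q$. So the bijection of Theorem \ref{above} commutes with $\sigma$.

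In the proof of Theorem \ref{dade}, both the set $\mathcal C(B)$ and its involution are described by this bijection and by the Clifford and Glauberman correspondences. Thus $\sigma$ maps $\mathcal C(B)$ to $\mathcal C(B^\sigma)$ and intertwines the involutions. In each of the three theorems, corresponding characters therefore have the same stabilizer in $\Gal(\Q^{\mathrm{ab}}/\Q)$, and so the same field of values.
\end{proof}

\begin{thebibliography}{GMT}
\bibitem[BC]{BC} D. J. Benson and J. F. Carlson, Nilpotent elements in the Green ring, \emph{J. Algebra} 104 (1986), 329--350.
\bibitem[B1]{B98} S. Bouc, R\'esolutions de foncteurs de Mackey, \emph{Proc. Sympos. Pure Math.} 63 (1998), 31--83.
\bibitem[B2]{B06} S. Bouc, The Dade group of a $p$-group, \emph{Invent. Math.} 164 (2006), 189--231.
\bibitem[BY]{BY} S. Bouc and E. Yal\c c\i n, Borel--Smith functions and the Dade group, \emph{J. Algebra} 311 (2007), 821--839.
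\bibitem[C]{Ch} S. Chen, A Galois-equivariant Dade--Glauberman--Nagao correspondence with central defect, arXiv:2609.37558.
\bibitem[D]{D80} E. C. Dade, A correspondence of characters, \emph{Proc. Sympos. Pure Math.} 37 (1980), 401--403.
\bibitem[tD]{tD} T. tom Dieck, \emph{Transformation Groups}, de Gruyter, 1987.
\bibitem[EO]{EO} P. Etingof and V. Ostrik, On semisimplification of tensor categories, arXiv:1801.04409.
\bibitem[GY]{GY} M. Gelvin and E. Yal\c c\i n, Dade groups for finite groups and dimension functions, arXiv:2007.05322.
\bibitem[GMT]{GMT} E. Giannelli, J. Murray and J. Tent, Alperin--McKay natural correspondences in solvable and symmetric groups for the prime $p=2$, arXiv:1707.02846.
\bibitem[I1]{I73} I. M. Isaacs, Characters of solvable and symplectic groups, \emph{Amer. J. Math.} 95 (1973), 594--635.
\bibitem[I2]{I86} I. M. Isaacs, Induction and restriction of $\pi$-special characters, \emph{Canad. J. Math.} 38 (1986), 576--604.
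\bibitem[I3]{I18} I. M. Isaacs, \emph{Characters of Solvable Groups}, Amer. Math. Soc., 2018.
\bibitem[IN]{IN} I. M. Isaacs and G. Navarro, Weights and vertices for characters of $\pi$-separable groups, \emph{J. Algebra} 177 (1995), 339--366.
\bibitem[KR]{KR} R. Kn\"orr and G. R. Robinson, Some remarks on a conjecture of Alperin, \emph{J. London Math. Soc.} 39 (1989), 48--60.
\bibitem[L]{L} F. Ladisch, Character correspondences induced by magic representations, arXiv:1004.4538.
\bibitem[N1]{N98} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge Univ. Press, 1998.
\bibitem[N2]{N02} G. Navarro, Vertices for characters of $p$-solvable groups, \emph{Trans. Amer. Math. Soc.} 354 (2002), 2759--2773.
\bibitem[N3]{N03} G. Navarro, A new character correspondence in groups of odd order, \emph{J. Algebra} 268 (2003), 8--21.
\bibitem[OW]{OW} T. Okuyama and M. Wajima, Character correspondence and $p$-blocks of $p$-solvable groups, \emph{Osaka J. Math.} 17 (1980), 801--806.
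\bibitem[P]{P} L. Puig, Weight parameterization of simple modules for $p$-solvable groups, arXiv:1005.3748.
\bibitem[R]{R} G. R. Robinson, Dade's projective conjecture for $p$-solvable groups, \emph{J. Algebra} 229 (2000), 234--248.
\bibitem[Th]{Th} J. Th\'evenaz, \emph{$G$-Algebras and Modular Representation Theory}, Oxford Univ. Press, 1995.
\bibitem[T1]{T08} A. Turull, Above the Glauberman correspondence, \emph{Adv. Math.} 217 (2008), 2170--2205.
\bibitem[T2]{T13} A. Turull, The strengthened Alperin--McKay conjecture for $p$-solvable groups, \emph{J. Algebra} 394 (2013), 79--91.
\bibitem[T3]{T17} A. Turull, Refinements of Dade's projective conjecture for $p$-solvable groups, \emph{J. Algebra} 474 (2017), 424--465.
\end{thebibliography}

\end{document}
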